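\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Norm}[1]{\left\|#1\right\|}

\title[A posteriori estimates beyond shock formation]
{A posteriori error estimates beyond shock formation\\ for the $p$-system with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

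\begin{abstract}
We derive an a posteriori error estimator for isentropic gas dynamics in one space
dimension which remains effective after shocks have formed. No smallness of the data is
required. Shocks may be born, reach any strength, collide and emit centred rarefactions.
The estimator bounds the squared $L_2$ error and the maximum norm of the primitive of the
error. It is linear in the $L_1$ residual of a reconstruction with finitely many shocks.
It holds for every entropy solution of bounded variation with values in a given compact
set, and its constant does not depend on the variation of that solution. All structural
conditions are imposed on the reconstruction. If the reconstruction is first order
accurate, the resulting $L_2$ bound is $\cO(h^{1/2})$, which is the best possible order for
a shock capturing scheme on a fixed mesh. The proof couples the relative entropy with
shifts to a maximum principle for the primitive of the error.
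\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic conservation laws describe compressible flows in which viscosity plays no role.
Their solutions develop shocks, and the shocks met in applications are often strong and
interact with each other. Finite volume and discontinuous Galerkin (DG) schemes compute
such flows routinely. A rigorous bound for the error of a given computation, however, is
available only in restricted situations.

For scalar equations such bounds follow from Kru\v{z}kov's theory \cite{KO00,DMO07}. For
systems, the relative entropy method \cite{Daf79,DiP79} was used in \cite{GMP15} for
semi-discrete DG schemes and by Dedner and Giesselmann \cite{DG16} for fully discrete ones.
These estimators contain the exponential of a Lipschitz constant, and they diverge under
mesh refinement once a shock is present. The estimators of \cite{Laf04,BCS21,GS23} allow
for shocks, but they rest on the $L_1$ theory and need small total variation, see also
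\cite{BG24}. Giesselmann and Krupa \cite{GK23} proposed to reach systems with large data by
means of the relative entropy with shifts. They carried out this programme for scalar
equations, with a loss of order when the data contain compressive parts.

The obstacle for systems is the lack of a suitable stability estimate. DiPerna
\cite{DiP79} proved uniqueness of piecewise Lipschitz solutions of genuinely nonlinear
$2\times2$ systems among solutions of bounded variation. The $L_1$ estimates near large
waves \cite{BC95,Lew04} need both solutions to be close in total variation to one wave
pattern, which cannot be checked for an unknown solution. The method of shifts
\cite{LV11,KV16} yields estimates for one shock between smooth states and for Riemann
problems \cite{Kru20,Kru21}. Combined with front tracking it gives uniqueness \cite{CKV22}
and H\"older stability \cite{CFK25} for reference solutions of small variation, and for
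large variation in the special cases of the isothermal gas and of Temple systems. These
last results allow the perturbed solution to be merely bounded with strong traces.

Our goal is an estimate for large data which passes through shock formation and through any
finite number of strong interactions without loss of order. We obtain it for the $p$-system
with a general convex pressure law. If $u$ is an entropy solution of bounded variation and
$v$ is a reconstruction with finitely many shocks, then
\[
 \fd(u(t)-v(t))\le C\Big(\fd(u(0)-v(0))+|\partial_tv+\partial_xf(v)|\big([0,T]\times\R\big)\Big),
\]
where $\fd(w)=\Norm{w}_{L_2}^2+\sup_x|\int_{-\infty}^xw|$. The constant is determined by a
compact set containing the values of $u$ and $v$ and by properties of $v$ which can be
checked a posteriori. The linear dependence on the residual is sharp. We know of no earlier
estimate of this kind for polytropic gases with large data, even if $v$ is an exact
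solution.

The two parts of $\fd$ control each other. The primitive of the error bounds the shifts,
and it also bounds the growth of the relative entropy in a steepening wave. This removes
the exponential factor. In turn, the relative entropy pays for the quadratic terms in a
maximum principle for the primitive. This coupling is the new idea. Its ingredients have a
history. Primitives were used for uniqueness in gas dynamics \cite{LX93}, for scalar error
estimates \cite{NT92}, and to pass from one entropy inequality to the viscosity solution
property for Burgers' equation \cite{DOW04}. Our backward rays are an infinitesimal form of
the extremal characteristics of Dafermos \cite{Daf10}. The weighted inequality at a shock
is due to \cite{KV16,GKV23}, and we include a short proof of the version we need.

The paper is organised as follows. Section~\ref{sec:rec} describes the reconstructions.
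Section~\ref{sec:tools} contains two pointwise inequalities and some calculus for functions
of bounded variation. In Section~\ref{sec:local} we prove local estimates near strong waves
and near the birth of a shock. They are applied to fully discrete schemes in
Section~\ref{sec:dg}.

\section{Reconstructions with shocks}\label{sec:rec}

\subsection{The system}
We consider
\begin{equation}\label{claw}
 \partial_tu+\partial_xf(u)=0\ \text{ on }(0,T)\times\R,\qquad f(u)=(-u_2,p(u_1)),
\end{equation}
with specific volume $u_1>0$ and velocity $u_2$. The pressure is smooth, $p'<0$, $p''>0$
and $p(u_1)\to\infty$ as $u_1\to0$. This includes polytropic gases and shallow water in
Lagrangian coordinates. We put $c=\sqrt{-p'}$ and write $p(u),c(u)$ for $p(u_1),c(u_1)$.
The eigenvalues are $\lambda_\pm=\pm c$, with left eigenvectors $\ell_\pm=(\mp c,1)$. The
entropy pair is $\eta=\frac12u_2^2+P(u_1)$, $q=pu_2$, where $P'=-p$, so that
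$\eta'=(-p,u_2)$. We use the relative quantities
\begin{align*}
 \eta(u|v)&=\eta(u)-\eta(v)-\eta'(v)\cdot(u-v),& q(u|v)&=(p(u)-p(v))(u_2-v_2),\\
 p(u|v)&=p(u)-p(v)+c(v)^2(u_1-v_1)\ge0,& q_V(u|v)&=q(u|v)-V\eta(u|v).
\end{align*}

A \emph{shock} is a pair $u^-\ne u^+$ which satisfies the Rankine--Hugoniot conditions with
a speed $\varsigma$ and has nonnegative dissipation
\begin{equation}\label{diss}
 d=q_\varsigma(u^-|v)-q_\varsigma(u^+|v).
\end{equation}
This number does not depend on $v$, and $d=\cO(|u^+-u^-|^3)$. The shocks of the
$(-)$-family are the pairs with $p(u^+)>p(u^-)$ for which $j=u_2^--u_2^+$ is positive and
\begin{equation}\label{hug}
 j^2=(p(u^+)-p(u^-))(u_1^--u_1^+).
\end{equation}
They satisfy $p(u^+)-p(u^-)=|\varsigma|j$ and $-c(u^+)<\varsigma<-c(u^-)$. We call their
left side \emph{upstream} and their right side \emph{downstream}. The reflection
$(x,u_2)\mapsto(-x,-u_2)$ exchanges the two families. Whatever is stated for one family is
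also used in reflected form for the other.

Fix a compact convex set $\fK\subset(0,\infty)\times\R$, of arbitrary size, and $L>0$.

\begin{definition}[Entropy solution]\label{def:sol}
An entropy solution is a weak solution $u\in C([0,T];L_{1,\mathrm{loc}})$ of \eqref{claw}
with values in $\fK$ which satisfies $\partial_t\eta(u)+\partial_xq(u)\le0$, is constant
for $x\le-L$ and for $x\ge L$, and has $\sup_t\mathrm{TV}(u(t))<\infty$.
\end{definition}

No constant below depends on $\mathrm{TV}(u(t))$.

\subsection{Reconstruction}

\begin{definition}[Reconstruction and residual]
A reconstruction is a function $v\in C([0,T];L_{1,\mathrm{loc}})$ with values in $\fK$ and
bounded variation in $x$, equal to $u$ for $|x|\ge L$, with the following structure. It is
locally Lipschitz away from finitely many lines $t=\mathrm{const}$ and finitely many
Lipschitz curves $x=s_\alpha(t)$. Its traces $v_L(t),v_R(t)$ on each curve form a shock,
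whose speed $\varsigma_\alpha(t)$ may differ from $s_\alpha'(t)$. Its residual is
\begin{equation}\label{res}
 r(t)=\int_{\R\setminus\{s_\alpha(t)\}}|\partial_tv+\partial_xf(v)|\,dx
 +\sum_\alpha|s_\alpha'-\varsigma_\alpha|\,|v_R-v_L|,
\end{equation}
and we require $r\in L_1(0,T)$.
\end{definition}

We set $w=u-v$ and $W(t,x)=\int_{-\infty}^xw(t,y)\,dy$. Then
\begin{equation}\label{Weq}
 \partial_xW=w,\qquad|\partial_tW+f(u)-f(v)|\le r(t).
\end{equation}
The characteristic components of $W$ are $Z_\pm=\ell_\pm(v)\cdot W$.

Let $\Lambda$ be the speed in Lemma~\ref{lem:speed}, which depends only on $p$ and $\fK$.
A \emph{trapezoid} is a set $\cT=\{t'\le t\le t'',\ x\in I(t)\}$ with nondegenerate
sections $I(t)=[y_-(t),y_+(t)]$ and $y_\pm'=\mp\Lambda$. Its height is $\tau=t''-t'$. We
write $\partial_\pm=\partial_t+\lambda_\pm(v)\partial_x$. In the next two definitions
$M\ge1$, bounds on derivatives hold almost everywhere off the shocks, and each shock of
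family $i$ is required to satisfy
\begin{equation}\label{lax}
 \lambda_i(v_L)-s'\ge|v_R-v_L|/M,\qquad s'-\lambda_i(v_R)\ge|v_R-v_L|/M .
\end{equation}

\begin{definition}[Strong waves]\label{def:S}
A trapezoid is of \emph{type S} with parameter $M$ if, with time running over $[0,\tau]$,
the following holds.
\begin{enumerate}[(S1)]
\item $|I(\tau)|\ge1/M$, $\mathrm{TV}(v(t);I(t))\le M$, and
$|\nabla v|\le M/t$, $\partial_\pm c(v)\le M$, $\partial_xv_2\ge-M$.
\item There are at most $M$ shocks. Each exists for $0<t<\tau$, has $|v_R-v_L|\ge1/M$, and
stays at distance at least $1/M$ from the sides.
\item At each time the shocks lie in disjoint open intervals, called \emph{lanes}, on which
$|\nabla v|\le M$. Each end of the lane of $s_\alpha$ is at distance at least $(\tau-t)/M$
from $s_\alpha(t)$, except that the downstream end may instead be the line
$x=s_\alpha(0)$.
\end{enumerate}
\end{definition}

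\begin{definition}[Birth of a shock]\label{def:B}
A trapezoid is of \emph{type B} with parameter $M$ if its diameter is at most the number
$\varrho_0(p,\fK,M)$ fixed in Section~\ref{subs:B} and if, after a translation and possibly
a reflection, the following holds. It contains the origin, and its sections contain
$[-2\Lambda\tau,2\Lambda\tau]$. Its only shock is a $(-)$-shock $x=s(t)$, $t>0$, with
$s(0)=0$. For some state $v_*$ and some $\nu\in[1/M,1]$:
\begin{enumerate}[(B1)]
\item $|v-v_*|\le M(|t|+|x|)^{1/M}$ and $|\partial_xv|\le M/|t|$.
\item $|\partial_-v|\le M$ and $|\partial_xv|\le M(M+\partial_xc(v))$.
\item $t^\nu/M\le|v_R-v_L|\le Mt^\nu$ and $|v_L'|+|v_R'|\le Mt^{\nu-1}$.
\end{enumerate}
\end{definition}

\begin{definition}[Admissible reconstruction]\label{def:adm}
A reconstruction is admissible if $[0,T]\times[-L,L]$ can be cut into finitely many time
slabs, each covered by finitely many trapezoids of type S or B with the same time interval
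as the slab. The \emph{parameters} of $v$ are the number of these trapezoids, their heights
and their values of $M$.
\end{definition}

\begin{remark}[Meaning of the conditions]
Type S allows Riemann problems of any amplitude at the bottom of a trapezoid, with outgoing
shocks and centred rarefactions as in \cite{LY85}. At the top any number of shocks may
collide. Type B is modelled on the solutions constructed near a nondegenerate blow-up point
in \cite{Leb94,CD01,Kon02}, for which $\nu=\frac12$. Condition (B2) says that only the
compressive wave of the $(-)$-family is steep. Each trapezoid has its own $M$, so a newborn
shock is treated by type S in the following slab.
\end{remark}

\section{Pointwise inequalities and derivatives along rays}\label{sec:tools}

In this section constants depend only on $p$ and $\fK$, unless stated otherwise. Regard $c$
as a function of the pressure and put $\kappa=-\frac{d}{dp}c^{-2}>0$. For two states $u,v$
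let
\[
 w=u-v,\qquad \tilde p=p(u)-p(v),\qquad\beta=w_2+\tilde p/c(u).
\]
Since $du_1=-c^{-2}dp$, completing a square gives
\begin{equation}\label{square}
 q_{-c(u)}(u|v)=c(u)\big(\tfrac12\beta^2+Q(p(u),p(v))\big),
\end{equation}
where
\begin{equation}\label{Q}
 Q(p,\bar p)=\int_{\bar p}^p(\vartheta-\bar p)\big(c^{-2}(\vartheta)-c^{-2}(p)\big)\,d\vartheta
 =\tfrac\kappa6(p-\bar p)^3+\cO(|p-\bar p|^4).
\end{equation}

\subsection{Backward speeds}
The following inequality is the basis of the maximum principle.

\begin{lemma}[Backward speeds]\label{lem:speed}
There are $c_0,C_0,K_0>0$ and $\Lambda>\max_\fK c$, with $|q(u|v)|\le\Lambda\eta(u|v)$ on
$\fK\times\fK$, such that the following holds for all $K\ge K_0$. Call $(u,v)\in\fK\times\fK$
\emph{slow} if $K|w|\le C_0$ and $K\tilde p\ge-\frac{11}4c(v)$, and \emph{fast} otherwise.
Put $V_-(u,v)=-c(u)$ for slow pairs, $V_-(u,v)=-\Lambda$ for fast pairs, and
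\[
 J(V)=(V+c(v))\,\ell_-(v)\cdot w-p(u|v)+Kq_V(u|v).
\]
Then $J(V_-)\ge c_0(|w|^2+K\beta^2)$ for slow pairs. For fast pairs, $J(V_-)\ge c_0|w|^2$ and
$|w|\ge c_0/K$.
\end{lemma}

\begin{proof}
Let $c$ and $\kappa$ be evaluated at $v$. We first show that fast pairs satisfy
\begin{equation}\label{fast}
 K\eta(u|v)-\ell_-(v)\cdot w\gtrsim K|w|^2 .
\end{equation}
If $K|w|>C_0$ this holds once $C_0$ is large. Otherwise $X=-K\tilde p/c>\frac{11}4$. With
$Y=Kw_2$, the left hand side of \eqref{fast} multiplied by $K$ equals
\[
 \tfrac12(X-1)^2+\tfrac12(Y-1)^2-1+\cO(1/K)\ge\tfrac{17}{32}+\cO(1/K),
\]
which gives \eqref{fast} because $K|w|\le C_0$. Now
$J(-\Lambda)=J(-c)+(\Lambda-c)(K\eta(u|v)-\ell_-\cdot w)$ and $|J(-c)|\lesssim K|w|^2$. This
proves the claim for fast pairs, with $\Lambda$ independent of $K$.

For slow pairs we use
\begin{gather*}
 c-c(u)=-\tfrac12\kappa c^3\tilde p+\cO(\tilde p^2),\qquad
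 \ell_-(v)\cdot w=\beta-2\tilde p/c+\cO(\tilde p^2),\\
 p(u|v)=\tfrac12\kappa c^2\tilde p^2+\cO(|\tilde p|^3).
\end{gather*}
Together with \eqref{square}, \eqref{Q} and $K|w|\le C_0$ this yields
\[
 J(-c(u))=\kappa c^2\tilde p^2\Big(\frac12+\frac{K\tilde p}{6c}\Big)+\frac{Kc(u)}2\beta^2
 +\cO\big(|\beta||\tilde p|+\tilde p^2/K\big).
\]
The bracket is at least $\frac1{24}$, and $|w|^2\lesssim\tilde p^2+\beta^2$. The claim
follows for large $K$.
\end{proof}

We write $V_+$ for the reflected speed. In all cases
\begin{equation}\label{near}
 |V_\pm-\lambda_\pm(v)|\lesssim K|w|,
\end{equation}
and the factor $K$ can be omitted for slow pairs.

\subsection{Weighted relative entropy at a shock}
For a $(-)$-shock $(v_L,v_R)$ with states in $\fK$ and $k>1$ we put
$\pi=p(v_R)-p(v_L)$ and
\[
 \Phi(u)=k\eta(u|v_L)-\eta(u|v_R),\qquad\Psi(u)=kq(u|v_L)-q(u|v_R).
\]
With $[\eta']=\eta'(v_R)-\eta'(v_L)$ we have
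\begin{equation}\label{Phi}
\begin{split}
 \Phi(u)&=(k-1)\eta(u|v_L)+[\eta']\cdot(u-v_L)-\eta(v_L|v_R),\\
 \Psi(u)&=(k-1)q(u|v_L)+[\eta']\cdot(f(u)-f(v_L))-q(v_L|v_R).
\end{split}
\end{equation}
The next lemma is a uniform version of the inequalities of \cite{KV16} in case (a) and of
\cite{GKV23} in case (b).

\begin{lemma}[Contractive weights]\label{lem:contr}
There are $k_1,\pi_1>0$, and for every $\pi_0>0$ there is $k_0$, with the following
property. Suppose that
\[
 \text{(a) }\ \pi\ge\pi_0\text{ and }k\ge k_0,\qquad\text{or}\qquad
 \text{(b) }\ \pi\le\pi_1\text{ and }k=1+k_1\pi .
\]
If $\Phi(u)\le0$, then $-c(u)\Phi(u)-\Psi(u)\le0$, and $\varsigma\Phi(u)-\Psi(u)\le d$ for
every $(-)$-shock $(u,u^+)$ with speed $\varsigma$ and dissipation $d$.
\end{lemma}

\begin{proof}
Put $\vartheta=p(u)-p(v_L)$ and $y=u_2-v_{L,2}$. Let $\varsigma_0$ be the speed of
$(v_L,v_R)$ and $j_0=\pi/|\varsigma_0|$. In case (b), $o(1)$ refers to $k_1\to\infty$ and
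$k_1\pi_1\to0$.

The function $\Phi$ is convex and $\Phi(v_L)<0$. The set $\{\Phi\le0\}$ lies within
distance $Ck^{-1/2}$ of $v_L$ in case (a). By \eqref{Phi} it lies within distance $C/k_1$ in
case (b). In the latter case we have on this set, with $c=c(v_L)$, $X=-k_1\vartheta/c$ and
$Y=k_1y$,
\[
 k_1\Phi/\pi=\tfrac12(X^2+Y^2)-(X+Y)/c+o(1).
\]
Hence $cX\le1+\sqrt2+o(1)$, so that
\begin{equation}\label{52}
 k_1\vartheta\ge-\tfrac52 .
\end{equation}

We have to show that
\[
 \cD(u,u^+)=\varsigma\Phi(u)-\Psi(u)-d=q_\varsigma(u^+|v_R)-kq_\varsigma(u|v_L)
\]
is nonpositive, where $u^+=u$, $\varsigma=-c(u)$ is included. Parametrise $u^+$ by its
pressure. Differentiating the Rankine--Hugoniot conditions gives
$d'=-\varsigma'\eta(u|u^+)$, and thus
\begin{equation}\label{Dprime}
 \cD'=\varsigma'\big(\Phi(u)+\eta(u|u^+)\big).
\end{equation}
Here $\varsigma'<0$, and $\eta(u|u^+)$ increases from $0$ to $\infty$. So $\cD$ attains its
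maximum at a pair with
\begin{equation}\label{crit1}
 \eta(u|u^+)=-\Phi(u).
\end{equation}
Since $-\Phi(u)\le\eta(u|v_R)$, the state $u^+$ lies in a compact set independent of $k$.

\emph{Case one: $\Phi(u)<0$.} Then $u^+\neq u$, and $\varsigma$ is an eigenvalue of neither
$f'(u)$ nor $f'(u^+)$. We vary $u$ with $\varsigma$ fixed, so that
$(f'(u^+)-\varsigma)du^+=(f'(u)-\varsigma)du$. At the maximum this gives
\begin{equation}\label{crit2}
 \eta'(u^+)-\eta'(v_R)=k(\eta'(u)-\eta'(v_L)).
\end{equation}
Thus $p(u^+)=p(v_R)+k\vartheta$ and $j=j_0-(k-1)y$. Let $\fv(p)$ be the specific volume and
$\eta^*(u)=\eta'(u)\cdot u-\eta(u)=\frac12u_2^2-\int^{p(u)}\fv$. By \eqref{crit2}, condition
\eqref{crit1} reads $\eta^*(u^+)-\eta^*(v_R)=k(\eta^*(u)-\eta^*(v_L))$, that is,
\[
 G(\vartheta):=\frac{j^2-j_0^2}{2(k-1)}+\int_0^\vartheta(\fv_--\fv_+)=0 .
\]
Here the indices $\mp$ denote evaluation at $p_-=p(v_L)+\vartheta$ and
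$p_+=p(v_R)+k\vartheta$, and $j^2=(p_+-p_-)(\fv_--\fv_+)$. We compute
\[
 G'=\tfrac32(\fv_--\fv_+)+\frac{(p_+-p_-)(kc_+^{-2}-c_-^{-2})}{2(k-1)} .
\]
The affine function $p_+-p_-$ is positive at $0$ and at $\vartheta$, hence in between.
There we also have $c_+^2/c_-^2\le k$. In case (a) this holds for large $k_0$, and in case
(b) it follows from $p_+-p_-\lesssim\pi$ for large $k_1$. So $G'>0$, and $G(0)=0$ forces
$\vartheta=0$. Then $j=j_0$, $y=0$ and $\cD=\cD(v_L,v_R)=0$.

\emph{Case two: $\Phi(u)=0$.} Then $u^+=u$ and
$-\cD=kq_{-c(u)}(u|v_L)-q_{-c(u)}(u|v_R)$. In case (a), \eqref{square} and \eqref{Q} give
$-\cD\ge-\cD(v_L,v_L)-Ck^{-1/2}$. The number $\cD(v_L,v_L)$ does not depend on $k$, and by
\eqref{Dprime} it is less than $\cD(v_L,v_R)=0$. By compactness, $\cD<0$ for large $k_0$.

In case (b) the two values of $\beta$ in \eqref{square} differ by
$\pi(|\varsigma_0|^{-1}-c(u)^{-1})=\cO(\pi(\pi+|\vartheta|))$. Since
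$k\beta^2-(\beta+z)^2\ge-kz^2/(k-1)$, the squares contribute at least
$-C\pi(\pi^2+\vartheta^2)/k_1$. Moreover
$\partial_{\bar p}Q=-\frac\kappa2(p-\bar p)^2(1+o(1))$, so the terms with $Q$ add up to
\[
 \tfrac\kappa6\pi\Big((1+o(1))\,k_1\vartheta^3+(1+o(1))(3\vartheta^2-3\vartheta\pi+\pi^2)\Big).
\]
This is $\gtrsim\pi(\pi^2+\vartheta^2)$. For $\vartheta\ge0$ use that the quadratic form is
positive definite, and for $\vartheta<0$ use \eqref{52}. Hence $\cD\le0$ for large $k_1$.
\end{proof}

\subsection{Derivatives along rays}
Let $U$ and $\Sigma$ be the primitives in $x$ of $u$ and $\eta(u)$, normalised by
$\partial_tU=-f(u)$ and $\partial_t\Sigma=-q(u)$ for $x<-L$.

\begin{lemma}[Primitives of an entropy solution]\label{lem:ray}
For almost every $t$ and every $x$, the limits $u(t,x\pm)$ are equal or form a shock with
dissipation $d(t,x)$. Put $\mu_t=\sum_xd(t,x)\delta_x$. Along every forward or backward ray
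from $(t,x)$ with speed $V$, the functions $U$ and $\Sigma$ have the one-sided derivatives
\[
 Vu-f(u),\qquad V\eta(u)-q(u)-\mu_t(\text{left of the ray}).
\]
Here a jump at $x$ is regarded as a line with its Rankine--Hugoniot speed, and $u$ is the
state on the side on which the ray lies. If the ray follows the jump, either side may be
used.
\end{lemma}

\begin{proof}
The function $u$ is Lipschitz in time with values in $L_1$. By \cite[Thm.~2.6]{Bre00}, for
almost every $t$ and all $x$ its rescalings about $(t,x)$ converge in $L_{1,\mathrm{loc}}$
to a constant or to a single jump between $u(t,x\pm)$. The limit is an entropy solution.
This gives the first assertion and the formula for $U$.

By the chain rule in $BV$, $-\partial_t\eta(u)-\partial_xq(u)=\mu_t\,dt$. Let $t$ also be a
Lebesgue point of $\mu_t(\R)$. The average of $\mu_{t'}$ over a time interval of length $h$
adjacent to $t$ has mass $\mu_t(\R)+o(1)$. By the convergence of the rescalings, the mass
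$d(t,y)+o(1)$ lies within $o(h)$ of the shock line through each jump point $y$. No mass is
left elsewhere, and the formula for $\Sigma$ follows.
\end{proof}

We use the following conventions and discard null sets of times without comment. On a
fixed Lipschitz curve $y$, a jump of $u$ travels with speed $y'(t)$ for almost every $t$,
because $U(t,y(t))$ is differentiable. We then use the left trace and count the jump as
lying to the right.

We denote by $\D_VF$ the limit of $h^{-1}(F(t,x)-F(t-h,x-Vh))$ along a sequence
$h\searrow0$ for which all quotients involved converge. A difference quotient of $v$ is a
limit of averages of $\partial_tv+V\partial_xv$, and the conditions in
Definitions~\ref{def:S} and~\ref{def:B} are convex in $\nabla v$. So we may write
$\D_Vv=\partial_tv+V\partial_xv$ with a gradient satisfying these conditions. Piecewise
defined quantities are evaluated on the side on which the ray lies. All our functions are
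Lipschitz in $x$, so tangent rays are covered by continuity in $V$.

At Lebesgue points of $r$ we obtain $\D_VW=Vw-f(u)+f(v)+\cO(r)$, and therefore
\begin{equation}\label{DZ}
 \D_VZ_\pm=(V-\lambda_\pm(v))\,\ell_\pm(v)\cdot w-p(u|v)\mp W_1\D_Vc(v)+\cO(r).
\end{equation}
Since $p(u|v)\ge0$, this gives
\begin{equation}\label{up}
 \D_VZ_\pm\le|W_1||\D_Vc(v)|+Cr\qquad\text{for }V=\lambda_\pm(v).
\end{equation}
For lower bounds we use the speeds $V=V_-(u(t,x+),v)$ and $V=V_+(u(t,x-),v)$. Every shock
of either family is faster than $-c(u^+)$. Hence the backward ray with speed
$V_-(u(t,x+),v)$ lies to the right of a jump and does see the state $u(t,x+)$. By
\eqref{DZ},
\begin{equation}\label{low}
 -\D_VZ_--Kq_V(u|v)\le-J(V)+|W_1||\D_Vc(v)|+Cr ,
\end{equation}
where $J(V)$ is bounded below by Lemma~\ref{lem:speed}.

The maximum principle is used in the following form. Let $m(t)$ be the maximum of
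$F(t,\cdot)$ over a union of closed intervals with Lipschitz endpoints. In our applications
$m$ is absolutely continuous. If the backward ray with speed $V$ from a maximum point stays
in the domain, then $m'(t)\le\D_VF$.

\begin{lemma}[Optimal shift]\label{lem:shift}
Let $s$ be a $(-)$-shock of $v$. Let $v_L,v_R,k$ be Lipschitz in $t$ and satisfy the
assumptions of Lemma~\ref{lem:contr}. For Lipschitz curves $l_-\le s\le l_+$ put
\[
 \gamma(t)=\min_{l_-(t)\le X\le l_+(t)}\int_{s(t)}^X\Phi_t(u(t,y))\,dy\le0 .
\]
Let $X$ be a minimiser. Suppose that $X>l_-(t)$, and that $X<l_+(t)$ or $l_+$ is constant.
Then, for almost every such $t$,
\[
 \gamma'\le d^-(t,X)+(\Psi-s'\Phi)(u(t,s-))-(k-1)\big(\mu_t(-\infty,X)-\mu_t(-\infty,s)\big)
 +\int_s^X(\partial_t\Phi_t)(u)\,dy ,
\]
where $d^-=d$ at $(-)$-shocks of $u$ and $d^-=0$ elsewhere.
\end{lemma}

\begin{proof}
Minimality gives $\Phi(u^-)\le0$ for $u^-=u(t,X-)$. If $u$ has a $(-)$-shock at $X$, we move
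$X$ forward with its speed $V$. Otherwise we move it with $V=-c(u^-)$, and the ray lies to
the left of any jump. In both cases $V<0$, so the moved point is a competitor for a short
time. As $\Phi-(k-1)\eta$ is affine, Lemma~\ref{lem:ray} gives the stated bound with
$V\Phi(u^-)-\Psi(u^-)$ in place of $d^-$. Now apply Lemma~\ref{lem:contr}.
\end{proof}

On a trapezoid, $\Norm{w(t)}$ is the $L_2$ norm and $\Norm{W(t)}$ the maximum norm on
$I(t)$.

\begin{lemma}[Short times]\label{lem:short}
Let $t'\le t\le t'+h$ and let $I\subset I(t)$ be an interval of length $h$. Then
\begin{equation}\label{aver}
 \Norm{W(t)}_{L_\infty(I)}\le\Norm{W(t')}+C\sup_{[t',t]}\Norm{w}_{L_1(I)}+\int_{t'}^tr .
\end{equation}
If the variation of $v$ on the sections is at most $M$, then, with $C$ depending also on
$M$,
\begin{equation}\label{crude}
 \Norm{W(t)}+\Norm{w(t)}^2\le C\Big(\Norm{W(t')}+\Norm{w(t')}^2+h+\int_{t'}^tr\Big).
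\end{equation}
\end{lemma}

\begin{proof}
Integrate \eqref{Weq} to estimate the mean of $W$ over $I$. The oscillation of $W$ on $I$ is
at most $\Norm{w}_{L_1(I)}$. This proves \eqref{aver}.

As in \cite{BG24}, cover $I(t)$ by intervals of length $h$ with bounded overlap. On the
backward trapezoid of each interval apply the relative entropy inequality with a constant
value of $v(t')$. Summation gives $\Norm{u(t)-v(t')}^2\lesssim\Norm{w(t')}^2+h$. Also
$\Norm{v(t)-v(t')}_{L_1}\lesssim h+\int r$. This bounds $\Norm{w(t)}^2$, and \eqref{aver}
then bounds $\Norm{W(t)}$.
\end{proof}

\section{Local stability estimates}\label{sec:local}

Throughout this section $\cT$ is a trapezoid with times $[t',t'']$, and $\delta>0$ satisfies
\[
 \delta\ge\Norm{W(t')}+\Norm{w(t')}^2+\int_{t'}^{t''}r .
\]
Our aim is the estimate
\begin{equation}\label{goal}
 \Norm{W(t)}+\Norm{w(t)}^2\le C\delta\qquad(t'\le t\le t'').
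\end{equation}

\subsection{Strong waves}

\begin{proposition}[Stability near strong waves]\label{prop:S}
If $\cT$ is of type S, then \eqref{goal} holds with $C$ depending only on $p$, $\fK$, $M$ and
an upper bound for $\tau$.
\end{proposition}

\begin{proof}
Let $A$ be a large number. Implicit constants depend on $p,\fK,M$, but not on $A$.

Cut $\cT$ into slices of equal height at most $A^{-2}$. They are of type S with parameter
$\max\{M,1/\min_\fK c\}$, because $|s_\alpha(t)-s_\alpha(0)|\ge t\min_\fK c$. So we may
assume $\tau\le A^{-2}$. If $\tau\le A^2\delta$, then \eqref{crude} proves the claim. Thus
we assume $A^2\delta<\tau\le A^{-2}$ and put
\[
 \cM=A^{3/4}\delta,\qquad b=A^{7/8}\delta,\qquad t_1=A\delta .
\]
By \eqref{crude}, $\Norm{W}+\Norm{w}^2\lesssim A\delta$ on $[0,t_1]$, and it suffices to
prove \eqref{goal} on $[t_1,\tau-t_1]$. We shrink the lanes so that their non-vertical ends
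are at distance exactly $(\tau-t)/M$ from the shock. Their length is then $\cO(\tau)$.

\emph{Step 1: the shifted relative entropy.}
Fix one $k$ for which Lemma~\ref{lem:contr}(a) applies to all shocks. Let $a$ be piecewise
constant, equal to $1$ at the left side, and $k$ times larger upstream of each shock than
downstream. Let $a_\alpha$ be its downstream value at $s_\alpha$. Let $\gamma_\alpha$ be the
minimum in Lemma~\ref{lem:shift} over the closed lane, $X_\alpha$ any minimiser and
$\xi_\alpha=X_\alpha-s_\alpha$. We call the interval between $s_\alpha$ and $X_\alpha$ a
\emph{sliver}. Let $\psi$ equal $v$ off the slivers. On a sliver let $\psi=v_L$ if
$\xi_\alpha>0$ and $\psi=v_R$ if $\xi_\alpha<0$. Let $\tilde a$ be $a$ with its jumps moved
to the $X_\alpha$. By (S3),
\begin{equation}\label{E}
 E(t):=\int_{I(t)}a\,\eta(u|v)+\sum_\alpha a_\alpha\gamma_\alpha
 =\int_{I(t)}\tilde a\,\eta(u|\psi)+\cO\Big(\sum\xi_\alpha^2\Big).
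\end{equation}
For points $x'<x''$ not in the interior of a sliver,
\begin{equation}\label{mass}
 W(x'')-W(x')=\sum\xi_\alpha(v_L-v_R)_\alpha
 +\cO\Big(|x''-x'|^{1/2}\Norm{u-\psi}+\sum\xi_\alpha^2\Big),
\end{equation}
with sums over the slivers between the two points. Apply this to the ends of each sliver,
and use \eqref{E} and $|\xi_\alpha|\lesssim\tau$. We find
\begin{equation}\label{xi}
 \sum|\xi_\alpha|\lesssim\Norm{W}+\max\{E,0\},\qquad
 \Norm{w}^2\lesssim\max\{E,0\}+\sum|\xi_\alpha| .
\end{equation}

We argue by continuity. Assume that $E\le\cM$ on $[0,t^*]$ and $\Norm{W}\le\cM$ on
$(t_1,t^*]$ for some $t^*\le\tau-t_1$. We will improve both bounds. By \eqref{xi},
$|\xi_\alpha|\lesssim A\delta$ for $t\le t_1$, and $|\xi_\alpha|\lesssim\cM$ afterwards. In
both cases $|\xi_\alpha|<(\tau-t)/M$ for large $A$. So Lemma~\ref{lem:shift} applies.

Between the shocks we have the relative entropy identity
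\begin{equation}\label{relent}
 \partial_t\eta(u|v)+\partial_xq(u|v)=-\mu_t-\partial_xv_2\,p(u|v)
 -(\partial_tv+\partial_xf(v))\cdot\eta''(v)w .
\end{equation}
We differentiate $E$. The fluxes through the sides have a favourable sign. At a $(-)$-shock
the integral produces $-a_\alpha(\Psi-s'\Phi)(u(t,s-))$, which cancels the corresponding
term in Lemma~\ref{lem:shift}. The terms with $\mu_t$ add up to
$-\int\tilde a\,d\mu_t$, where $\tilde a(X_\alpha)=a_\alpha$. This absorbs the terms
$a_\alpha d^\mp(t,X_\alpha)$. No jump of $u$ is needed twice, since two minimisers can
coincide only for shocks of different families. By (S1) and (S3),
\begin{equation}\label{Eprime}
 E'\lesssim\Norm{w}^2+\sum|\xi_\alpha|+r\lesssim A\delta+r .
\end{equation}
Since $E(0)\lesssim\delta$ and $\tau\le A^{-2}$, we conclude that on $[0,t^*]$
\begin{equation}\label{Esmall}
 |E|+\Norm{u-\psi}^2+\sum\xi_\alpha^2\lesssim\delta .
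\end{equation}
This improves the first bound, and we may assume $t^*\ge t_1$.

\emph{Step 2: the initial layer.} We claim that
\begin{equation}\label{layer}
 \Norm{W(t)}\lesssim A^{1/2}\delta\qquad(0\le t\le t_1).
\end{equation}
During $[0,t_1]$ each shock and its sliver stay within distance $Ct_1$ of $s_\alpha(0)$. Two
shocks of one family are separated by the upstream part of a lane, hence by a distance
$\gtrsim At_1$. So, for a given shock, we can find two intervals of length $t_1$, one on each
side and within distance $Ct_1$, which meet no shock or sliver during $[0,t_1]$. They enclose
at most one further shock, and it belongs to the other family.

On these intervals \eqref{aver} and \eqref{Esmall} give
$|W|\lesssim(t_1\delta)^{1/2}=A^{1/2}\delta$. The jump $v_L-v_R$ is parallel to
$(1,-\varsigma)$, so jumps of different families are uniformly linearly independent. Hence
\eqref{mass} yields $|\xi_\alpha|\lesssim A^{1/2}\delta$. It follows that
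$\Norm{w}_{L_1(I)}\lesssim A^{1/2}\delta$ for every interval of length $t_1$, and
\eqref{aver} proves \eqref{layer}.

\emph{Step 3: the maximum principle.} For $t_1\le t\le t^*$ let $\Omega(t)$ be $I(t)$ with
the zones $|x-s_\alpha|<b$ removed. Since $\cM\ll b\ll t_1$, the zones contain the $X_\alpha$,
and the sets $|x-s_\alpha|\le2b$ lie in the lanes. For $x\in\Omega(t)$ let $H^-(t,x)$ and
$H^+(t,x)$ be the parts of $E$ to the left and to the right of $x$. As in \eqref{E} and
\eqref{Eprime},
\begin{equation}\label{H}
 |H^\pm|\lesssim\delta,\qquad\D_VH^\pm\le\pm a\,q_V(u|v)+C(\cM+r).
\end{equation}
We consider the four functions
\[
 F\in\{Z_-,\ Z_+,\ -Z_-+KH^-/a,\ -Z_++KH^+/a\}
\]
with the speeds $\lambda_-(v)$, $\lambda_+(v)$, $V_-$ and $V_+$, respectively. We fix
$K\ge K_0$, independent of $A$, such that within distance $2b$ of a shock the slow speeds of
its family lie on the same side of $s_\alpha'$ as the characteristic speed. This is possible
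by \eqref{lax}. We use the weight
\[
 \omega=\bar\omega\,(1+\varphi)\,c(v)^{-2}.
\]
Here $\varphi=2-|x-s_\alpha|/b$ at upstream distances between $b$ and $2b$ from a shock, and
$\varphi=0$ elsewhere. The factor $\bar\omega$ is piecewise constant, equals $1$ at the left
side, and is $k_2$ times larger downstream of each shock than upstream. The constant $k_2$
is fixed below. Let $m(t)$ be the maximum of $F/\omega$ over $\Omega(t)$ and the four
functions. Then $m\lesssim\cM$ and
\begin{equation}\label{Zm}
 |Z_\pm|\le m\omega+C\delta\quad\text{on }\Omega(t).
\end{equation}
We claim that, for a suitable $C_1$,
\begin{equation}\label{mprime}
 m'\lesssim r+\cM+\cM^2/t^2\qquad\text{whenever }m>C_1A^{1/2}\delta .
\end{equation}

We first check that the backward ray from a maximum point stays in $\Omega$. This is clear at
the sides of $\cT$. Consider the edges $x_L=s-b$ and $x_R=s+b$ of the zone of a $(-)$-shock.

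Between $x_L-b$ and $x_L$ each $F$ changes by $\cO((b\delta)^{1/2})=\cO(A^{1/2}\delta)$, by
\eqref{mass} and \eqref{H}. The weight grows by a factor $2+\cO(b)$. So the maximum is not
attained at $x_L$ if $C_1$ is large.

At $x_R$ the two speeds of the $(-)$-family are less than $s'$, and their backward rays
enter $\Omega$. For the $(+)$-family we use that $(\varsigma,1)$ is orthogonal to
$v_L-v_R$. By \eqref{mass}, $(\varsigma,1)\cdot W$ changes by $\cO(A^{1/2}\delta)$ across
the zone. With $c=c(v(t,x_R))$ we have
\[
 (\varsigma,1)\cdot W(x_R)=\frac{c+|\varsigma|}{2c}Z_+(x_R)+\frac{c-|\varsigma|}{2c}Z_-(x_R),
\]
and $|c-|\varsigma||/(c+|\varsigma|)\le\kappa_0$ for some $\kappa_0<1$. Therefore \eqref{Zm}
gives
\[
 |Z_+(x_R)|\le(\kappa_0+C/k_2)\,m\,\omega(x_R)+CA^{1/2}\delta .
\]
We fix $k_2$ so that the bracket is less than $1$. For large $C_1$, neither function of the
$(+)$-family attains the maximum at $x_R$.

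At a maximum point we thus have $\omega m'\le\D_VF-m\D_V\omega$. By \eqref{up}, \eqref{low}
and \eqref{H},
\begin{equation}\label{interior}
 \omega m'\le-\hat J+|W_1||\D_Vc|+2m\omega\frac{\D_Vc}c-m\omega\frac{\D_V\varphi}{1+\varphi}
 +C(\cM+r),
\end{equation}
where $c=c(v)$. Here $\hat J=0$ and $V=\lambda_\pm(v)$ for $F=Z_\pm$, and
$\hat J\ge c_0|w|^2$ for the other two functions. Write
$\D_Vc=\partial_\pm c+(V-\lambda_\pm)\partial_xc$. By \eqref{Zm}, $|W_1|\le2m\omega/c$. So a
negative value of $\partial_\pm c$ makes a nonpositive contribution to \eqref{interior}. A
positive value contributes $\cO(\cM)$ by (S1). If $V\ne\lambda_\pm$, then by \eqref{near} the
remaining part contributes at most
\[
 C\cM|w|/t\le\tfrac12c_0|w|^2+C\cM^2/t^2 .
\]
Finally $\D_V\varphi\ge0$, because upstream all speeds point towards the shock. The only
exception is the fast speed of the shock's own family. In that case the term with $\varphi$
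is $\cO(\cM/b)=\cO(A^{-1/8})$, which is less than $\frac12c_0|w|^2$ since $|w|\ge c_0/K$.
This proves \eqref{mprime}.

\emph{Step 4: conclusion.} We integrate \eqref{mprime} and use \eqref{layer} and
$\cM^2/t_1=A^{1/2}\delta$. This gives $m\lesssim A^{1/2}\delta$, and so
$|W|\lesssim A^{1/2}\delta$ on $\Omega(t)$. Applying \eqref{mass} across each zone, we get
$|\xi_\alpha|\lesssim A^{1/2}\delta$. With \eqref{Esmall}, the $L_1$ norm of $w$ on each zone
is $\cO(A^{1/2}\delta)$. Hence $\Norm{W}+\Norm{w}^2\lesssim A^{1/2}\delta$. For large $A$
this improves the second bound, so the estimates hold up to $t^*=\tau-t_1$.
\end{proof}

\subsection{Shock formation}\label{subs:B}
Near the birth of a shock the Lipschitz constant of $v$ is not integrable in time, and we
cannot use \eqref{relent}. We use instead that the variation of $v$ is small there, and
integrate by parts against $W$.

\begin{proposition}[Stability through shock formation]\label{prop:B}
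There is $\varrho_0=\varrho_0(p,\fK,M)>0$ such that \eqref{goal} holds on every trapezoid of
type B, with $C$ depending only on $p$, $\fK$, $M$ and a lower bound for $\tau$.
\end{proposition}

\begin{proof}
We choose, in this order, $K$ large, $A\ge K$ large, and $\theta\le1/A$ small, and we set
$\varrho_0=\theta^M$. Implicit constants depend only on $p,\fK,M$, and $C_K$ may also depend
on $K$. By (B1) and (B2), the oscillation of $v$ and its variation on each section are
$\cO(\theta)$. By \eqref{crude} we may assume that $\delta$ is small in terms of all these
numbers and of $\tau$. The symbol $o(\cdot)$ refers to $\delta\to0$. Put
\[
 \cM=A\delta,\qquad t_1=A^{3/2}\delta,\qquad t_2=\delta^{1/(1+5\nu/2)},\qquad\sigma(t)=t^\nu .
\]
Then $t_1<t_2$, $t_2^{1+3\nu}\le\delta$ and $\cM=o(t_2^{1+2\nu})$. We assume
$\Norm{W}+\Norm{w}^2\le\cM$ up to some time and improve this bound.

By (B2), for $|V|\le\Lambda$,
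\begin{equation}\label{trans}
 |\D_Vv|\le C\pm M\D_Vc(v)\qquad\text{if }\pm(V-\lambda_-(v))\ge0 .
\end{equation}
So the variation of $v$ along the sides of $\cT$ is $\cO(\theta)$. We write $e(t)$ for any
nonnegative function with $\int e\lesssim\delta$. Since $\theta\cM\le\delta$, examples are
$r$, $\cM$, $\cM t^{\nu-1}$ for $t>0$, and $\cM|\frac d{dt}v(t,y_\pm(t))|$. For $t>0$ define
the width
\[
 b(t)=\min\big\{\sigma(t)/(4M^3),\ C_2\cM\max\{t,t_2\}^{-\nu}\big\},
\]
where $C_2=C_2(p,\fK,M)$ is fixed in Step 1. Then $b=o(1)$ and $|b'|\le b/t$. The product
$\sigma b$ is nondecreasing and equals $C_2\cM$ for $t\ge t_2$. Moreover
\begin{equation}\label{Mb}
 \sigma\lesssim\cM/b\lesssim A^{-1/2}\qquad(t\ge t_1).
\end{equation}

\emph{Step 1: the entropy.} Define
\[
 N^-(t,x)=\int_{y_-}^x(\eta(u)-\eta(v))\,dy-\big[\eta'(v)\cdot W\big]_{y_-}^x .
\]
Let $N^+$ be the same expression on $(x,y_+)$, and $N=N^-+N^+$. Integration by parts shows
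that these differ from the corresponding integrals of $\eta(u|v)$ by
$\int W\cdot d\eta'(v)=\cO(\theta\cM)=\cO(\delta)$. Let $d_v(t)\lesssim\sigma^3$ be the
dissipation of the shock of $v$. The entropy balance of $v$ holds with the source
$-d_v\delta_s$, up to a measure of mass $\cO(r)$. So Lemma~\ref{lem:ray} gives
\begin{equation}\label{DN}
\begin{split}
 \D_VN^-&\le-q_V(u|v)-W\cdot\D_V\eta'(v)-\mu_t(y_-,x)+d_v1_{x>s}+e,\\
 \D_VN^+&\le q_V(u|v)+W\cdot\D_V\eta'(v)-\mu_t(x,y_+)+d_v1_{x<s}+e,
\end{split}
\end{equation}
and $N'\le-\mu_t(y_-,y_+)+d_v+e$. For $t<t_2$ the term $d_v$ can be included in $e$, and we
put $g(t)=0$.

For $t\ge t_2$ we have to compensate $d_v$ by dissipation of $u$. Let $k=1+k_1\pi(t)$ as in
Lemma~\ref{lem:contr}(b), and let $\gamma$ be the minimum in Lemma~\ref{lem:shift} over
$|X-s|\le b$. Within distance $b$ of the shock, $v$ differs from its traces by at most
$Mb/t=o(\sigma)$. By \eqref{Phi},
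\[
 \int_s^{s-b}\Phi(u)\ge b\,\eta(v_L|v_R)-C\sigma\big(\cM+b\,o(\sigma)\big).
\]
Since $\Phi(u)\ge\eta(v_R|v_L)+[\eta']\cdot(u-v_R)$, the analogous bound holds for
$\int_s^{s+b}\Phi(u)$. Both integrals are positive if $C_2$ is large, because
$\sigma b=C_2\cM$. So every minimiser satisfies $|X-s|<b$. We put
\[
 g(t)=(k-1)N^-(t,s-)+[\eta']\cdot W(t,s)+\gamma(t).
\]
For $|X-s|\le b$ the integrals $\int_s^X(u-v_L)$, $\int_s^X(u-v_R)$ and
$\int_s^X\eta(u|v_L)$ are $\cO(\cM)$. Thus $|g|\lesssim\sigma\cM\lesssim\delta$, and by (B3)
all terms in $g'$ which contain $k'$, $v_L'$ or $v_R'$ can be included in $e$. For the other
terms we use \eqref{DN} and Lemma~\ref{lem:shift}. By \eqref{Phi}, the terms containing
$u(t,s-)$ cancel and leave $-q_{s'}(v_L|v_R)=-d_v+\cO(r)$. The terms with $\mu_t$ add up to
$-(k-1)\mu_t(y_-,X)\le0$. Hence
\begin{equation}\label{gprime}
 g'\le d(t,X)-d_v+e .
\end{equation}
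It follows that $(N+g)'\le e$, apart from a jump of size $\cO(\delta)$ at $t_2$. Therefore
\begin{equation}\label{L2B}
 \Norm{w}^2+|N^\pm|\lesssim\delta .
\end{equation}

Put $z=x-s(t)$. Let $\chi$ be $0$ on $(-\infty,1]$, $1$ on $[2,\infty)$, and affine in
between. Set $H^\pm=N^\pm+\chi(\mp z/b)\,g$. Then $|H^\pm|\lesssim\delta$. Where
$\chi\neq0$, the point $X$ lies in the interval of integration. So \eqref{DN} and
\eqref{gprime} give
\begin{equation}\label{DH}
 \D_VH^\pm\le\pm\big(q_V(u|v)+W\cdot\D_V\eta'(v)\big)+e
 +C\sigma\Big(\sigma^2+\frac\cM b|V-s'|\Big)1_{0<\mp z<2b}.
\end{equation}

In Steps 2 and 3 we apply the maximum principle on $t\le-t_1$ and on $t\ge t_1$. For $t<0$
all terms which refer to the shock are omitted. The functions we use jump by at most
$C_K\delta$ at time $t_2$.

\emph{Step 2: three of the four bounds.} By \eqref{lax}, a backward ray with speed
$\lambda_-(v)$ from either side of the shock stays on that side. So \eqref{up} and (B2) give
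$(\max Z_-)'\le e$.

For the $(+)$-family consider $F=Z_+-B$ and $F=-Z_++KH^+-B$, where
\[
 B=C_3\cM\big(c(v)-c(v_*)+\sigma\,\chi(2+z/(2b))\big)
\]
and $C_3$ is large depending on $K$. Note that $|B|\le C_K\delta$. The speeds
$\lambda_+(v)$ and $V_+$ are positive, so $V-s'\gtrsim1$. The terms with derivatives of $v$
in \eqref{up}, \eqref{low} and \eqref{DH} are at most $CK\cM|\D_Vv|$. By \eqref{trans} they
are absorbed by $C_3\cM\D_Vc(v)$, up to $C_Ke$. The last part of $B$ has derivative
$\gtrsim C_3\sigma\cM/b$ on $-2b<z<0$, up to $C_Ke$. By \eqref{Mb} it absorbs $K$ times the
last term of \eqref{DH}.

Across the shock $F+B$ jumps by $\cO(K\sigma\cM)$, while $B$ increases by
$\gtrsim C_3\sigma\cM$. So $F(s+)\le F(s-)$, and from $s-$ the backward ray stays on the
left. We conclude that $(\max F)'\le C_Ke$ for both functions.

\emph{Step 3: the lower bound for $Z_-$.} Rays with speed $V_-$ may cross the shock in
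either direction, so we need a function which is continuous there. Put
$n(v)=\ell_-(v)+K\eta'(v)$ and $[n]=n(v_R)-n(v_L)$. Let $\zeta(y)=\max\{1-y,0\}$ for $y>0$
and $\zeta(y)=0$ for $y<0$. With $\varepsilon=K^{-1/2}$ define
\begin{align*}
 F&=-Z_-+KH^-+\zeta(z/b)\,[n]\cdot W-B,\\
 B&=\varepsilon\sigma\min\big\{2b,\max\{2b-z,0\}\big\}.
\end{align*}
The function $-Z_-+KH^-$ is the sum of $-n(v)\cdot W$ and a continuous function. So $F$ is
continuous in $x$. Also $0\le B\lesssim\varepsilon\cM$. We claim that
\begin{equation}\label{FB}
 \D_VF\le C_K(e+\cM^2/t^2)\qquad\text{for }V=V_-(u(t,x+),v(t,x+)).
\end{equation}

By (B1), (B2) and \eqref{near}, the terms with $\D_Vv$ in \eqref{low} and \eqref{DH} are at
most
\begin{equation}\label{own}
 C_K\cM(1+|w|/|t|)\le\tfrac14c_0|w|^2+C_K(e+\cM^2/t^2).
\end{equation}
Suppose that $z\ne0$ and that the ray lies outside $0<z<2b$. Then $\D_VB\ge0$, and
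Lemma~\ref{lem:speed} proves \eqref{FB}.

Suppose next that $z=0$ and that the ray lies on the left, that is, $V>s'$. With
$u=u(t,s+)$, the pair $(u,v_R)$ is slow and $V=-c(u)$, but we need a lower bound for $J(V)$
at the pair $(u,v_L)$. If this pair is slow, Lemma~\ref{lem:speed} provides it. Otherwise
$|u-v_L|\ge c_0/K$. Replacing $v_R$ by $v_L$ changes $J(V)$ by $\cO(K\theta)$, so
$J(V)\ge\frac12c_0|u-v_L|^2$ for small $\theta$. Again \eqref{FB} follows.

It remains to consider rays in $0<z<2b$. Since $\partial_xc(v)\ge-M$, condition \eqref{lax}
and the choice of $b$ give $\Delta:=s'-\lambda_-(v)\gtrsim\sigma$. We have
\[
 \D_VB\ge\varepsilon\sigma(s'-V)-o(\sigma^2).
\]
Indeed $b$ is nondecreasing for $t<t_2$, and $\sigma'b\lesssim\cM/t=o(\sigma^2)$ for
$t>t_2$. Put $Y=Vw-f(u)+f(v)$. By \eqref{Mb} and \eqref{DH}, the terms of $\D_VF$ not yet
accounted for are bounded by $C_Ke$ plus
\begin{equation}\label{rest}
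 CK\sigma\big(\sigma^2+A^{-1/2}|V-s'|\big)+|[n]\cdot Y|-\varepsilon\sigma(s'-V)+o(\sigma^2).
\end{equation}
For fast pairs this is $\cO(K\theta)$, which is less than $\frac12c_0|w|^2$ for small
$\theta$.

For slow pairs $s'-V=\Delta+\cO(|w|)$ and $Y=\beta\,(1,-c(u))+\cO(|w|^2)$. The jump
$[\eta']=-\pi(1,|\varsigma|^{-1})$ is almost orthogonal to this direction:
\[
 [\eta']\cdot(1,-c(u))=\pi\big(c(u)/|\varsigma|-1\big)=\cO\big(\sigma(|w|+\theta)\big).
\]
As $K|w|\le C_0$ and $K\theta\le1$, we get
\[
 |[n]\cdot Y|\le C\sigma|\beta|+CK\sigma|w|^2\le c_0K\beta^2+\tfrac14c_0|w|^2+C\sigma^2/K .
\]
Take $A$ so large that $CKA^{-1/2}\le\varepsilon/2$. Since
$C\varepsilon\sigma|w|\le\frac14c_0|w|^2+C\sigma^2/K$, the expression \eqref{rest} is at
most
\[
 c_0K\beta^2+\tfrac12c_0|w|^2+\sigma^2\big(C/K+CK\theta+o(1)\big)
 -\tfrac12K^{-1/2}\sigma\Delta .
\]
The sum of the last two terms is negative for large $K$ and small $\theta$ and $\delta$. The
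first two terms and the first term in \eqref{own} are absorbed by
$J\ge c_0(|w|^2+K\beta^2)$. This proves \eqref{FB}.

\emph{Step 4: conclusion.} We have $\cM^2/t_1=A^{1/2}\delta$. So Steps 2 and 3 give
$\Norm{W}\le C_KA^{1/2}\delta$ for $t\le-t_1$. By \eqref{aver} and \eqref{L2B}, $\Norm{W}$
grows on $[-t_1,t_1]$ by at most $C(t_1\delta)^{1/2}=CA^{3/4}\delta$. For $t\ge t_1$, Steps 2
and 3 then give
\[
 \Norm{W}\le C_KA^{3/4}\delta+CK^{-1/2}\cM .
\]
With \eqref{L2B} we obtain $\Norm{W}+\Norm{w}^2\le\cM/2$ if first $K$ and then $A$ is large.
By continuity the bound $\cM=A\delta$ holds on all of $\cT$.
\end{proof}

\section{Estimates for fully discrete schemes}\label{sec:dg}

Let $u_h^n$ be approximations of $u(t_n)$ which take the constant values of $u$ for
$|x|\ge L$. They may come from a Runge--Kutta DG scheme with any flux and any limiter, or
from any other method. Recall that
\[
 \fd(w)=\Norm{w}_{L_2(\R)}^2+\sup_x\Big|\int_{-\infty}^xw\Big| .
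\]

\begin{theorem}[A posteriori error bound]\label{thm:main}
Let $v$ be an admissible reconstruction with residual $r$. There is a constant $C$,
depending only on $p$, $\fK$ and the parameters of $v$, such that every entropy solution $u$
in the sense of Definition~\ref{def:sol} satisfies
\begin{equation}\label{main1}
 \sup_{0\le t\le T}\fd(u(t)-v(t))\le C\Big(\fd(u(0)-v(0))+\int_0^Tr\,dt\Big).
\end{equation}
In particular, for all $t_n\le T$,
\begin{equation}\label{main2}
 \fd(u(t_n)-u_h^n)\le2\,\fd(v(t_n)-u_h^n)+2C\Big(\fd(u(0)-v(0))+\int_0^Tr\,dt\Big).
\end{equation}
\end{theorem}

\begin{proof}
In each slab apply Proposition~\ref{prop:S} or Proposition~\ref{prop:B} to every trapezoid
and add the estimates. Outside $[-L,L]$ we have $w=0$, and $W$ is constant in $x$. So
$\fd(w(t))$ is bounded by a multiple of its value at the bottom of the slab plus $\int r$.
Induction over the slabs gives \eqref{main1}, and the triangle inequality gives
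\eqref{main2}.
\end{proof}

Since $\fd(w)\lesssim\Norm{w}_{L_1}$ for bounded $w$, the case $r=0$ is a stability theorem
for large solutions.

\begin{corollary}[Stability of large solutions]
If $v$ is an entropy solution which is also an admissible reconstruction, then every entropy
solution $u$ with the same values for $|x|\geq L$ satisfies
\[
 \Norm{u(t)-v(t)}_{L_2}\le C\Norm{u(0)-v(0)}_{L_1}^{1/2}\qquad(0\le t\le T).
\]
\end{corollary}

\begin{remark}[Sharpness and functionals]
Let $u$ be a single shock, and let $v$ be the same shock with its position or its speed
changed by $\epsilon$. Then both sides of \eqref{main1} are comparable to $\epsilon$. So
neither the linear dependence in the theorem nor the exponent in the corollary can be
improved. Note also that $|\int\phi\cdot w|\le\mathrm{TV}(\phi)\,\fd(w)$ for compactly
supported $\phi$. Thus \eqref{main2} bounds the error in every linear functional with a
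weight of bounded variation, and no dual problem has to be solved.
\end{remark}

As in \cite{DG16}, the order of the estimator is conditional on the accuracy of the
computation. We measure the accuracy of a reconstruction after aligning its shocks with the
exact ones.

\begin{theorem}[Conditional optimality]\label{thm:opt}
Let the entropy solution $u$ be itself an admissible reconstruction. Let $v_h$ be admissible
reconstructions with parameters which are uniform in $h$. Suppose that there are
homeomorphisms $\Theta_h$ of $[0,T]\times\R$ which map the shock curves of $v_h$ onto those
of $u$, such that $e_h=v_h-u\circ\Theta_h$ satisfies
\[
 \Norm{\Theta_h-\mathrm{id}}_{W^1_\infty}+\Norm{e_h}_{L_\infty}+\Norm{\nabla e_h}_{L_1}=\cO(h),
\]
where the gradient is taken off the shocks. If $\fd(u(t_n)-u_h^n)=\cO(h)$, then the right
hand side of \eqref{main2} is $\cO(h)$.

Conversely, let $u_h^n$ be piecewise polynomial of a fixed degree on a quasi-uniform mesh of
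width $h$. If a shock of $u$ in a trapezoid of type S lies in the middle third of a cell at
time $t_n$, and this cell lies in its lane, then
$\Norm{u(t_n)-u_h^n}_{L_2}^2\gtrsim h$ for small $h$.
\end{theorem}

\begin{proof}
Off the shocks the chain rule gives
\[
 |\partial_tv_h+\partial_xf(v_h)|\lesssim h\,|\nabla u|\circ\Theta_h+|\nabla e_h| .
\]
The right hand side has integral $\cO(h)$, since $u$ has bounded variation. The traces and
slopes of the shocks of $v_h$ differ from those of $u$ by $\cO(h)$. So the jump terms in
\eqref{res}, which equal $|s'(v_R-v_L)-f(v_R)+f(v_L)|$, are $\cO(h)$. Also
$\Norm{u(0)-v_h(0)}_{L_1}=\cO(h)$. Hence the right hand side of \eqref{main1} is $\cO(h)$.
By \eqref{main1} and the triangle inequality, $\fd(v_h(t_n)-u_h^n)=\cO(h)$ as well.

For the lower bound rescale the cell to unit length. There $u$ is within $\cO(h)$ of a step
function whose jump is at least $1/M$ and lies in the middle third. By compactness, such step
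functions have a uniformly positive $L_2$ distance from the polynomials of the given degree.
\end{proof}

\begin{remark}[Computing a reconstruction]
Away from shocks one can use the space-time reconstruction of \cite{DG16}. Near a captured
shock it is natural to discard the numerical layer, to extrapolate from both sides, to place
the jump by conservation, and to correct one trace so that \eqref{hug} holds.
Theorem~\ref{thm:main} applies to the outcome of any such procedure as soon as it satisfies
Definition~\ref{def:adm}. We have not proved that a particular scheme and post-processing
satisfy the assumptions of Theorem~\ref{thm:opt}. While the solution is smooth, the estimator
of \cite{DG16} gives the better $L_2$ bound. It can be used up to an intermediate time, from
which Theorem~\ref{thm:main} is then started.
\end{remark}

\begin{remark}[The class of exact solutions]
As in \cite{DG16}, we assume that an entropy solution with values in $\fK$ exists. We also
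assume that it has bounded variation. This is used only qualitatively, through
Lemma~\ref{lem:ray}, and no bound on the variation is needed. That matters because such
bounds are not known for general large data \cite{BCZ18}.
\end{remark}

\section{Conclusions}

We have proved an a posteriori error estimate for the $p$-system which holds through shock
formation and strong wave interactions, without any smallness of the data. The exponential
of the Lipschitz constant in earlier relative entropy estimators is replaced by a constant
which depends only on the range of the solutions and the wave pattern of the reconstruction.
The estimate is linear in the residual, whatever the number of interactions. For first order
accurate reconstructions it has the order of the true $L_2$ error of a shock capturing
scheme.

The constants arise from finitely many inequalities on compact sets of states. We have not
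evaluated them, they are likely to be pessimistic, and we have not implemented the estimator.
It also remains open to treat reconstructions with an unbounded number of weak shocks, and
the full Euler equations, where contact discontinuities add further reflections.

\begin{thebibliography}{DOW04}

\bibitem[BC95]{BC95} A.~Bressan and R.~M. Colombo.
Unique solutions of $2\times2$ conservation laws with large data.
\emph{Indiana Univ. Math. J.}, 44:677--725, 1995.

\bibitem[BCS21]{BCS21} A.~Bressan, M.~T. Chiri, and W.~Shen.
A posteriori error estimates for numerical solutions to hyperbolic conservation laws.
\emph{Arch. Ration. Mech. Anal.}, 241:357--402, 2021.

\bibitem[BCZ18]{BCZ18} A.~Bressan, G.~Chen, and Q.~Zhang.
On finite time BV blow-up for the p-system. arXiv:1710.03382.

\bibitem[BG24]{BG24} A.~Bressan and G.~Guerra.
Unique solutions to hyperbolic conservation laws with a strictly convex entropy.
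arXiv:2305.10737.

\bibitem[Bre00]{Bre00} A.~Bressan.
\emph{Hyperbolic Systems of Conservation Laws. The One-Dimensional Cauchy Problem}.
Oxford University Press, 2000.

\bibitem[CD01]{CD01} S.~Chen and L.~Dong.
Formation and construction of shock for $p$-system.
\emph{Sci. China Ser. A}, 44:1139--1147, 2001.

\bibitem[CFK25]{CFK25} G.~Chen, C.~Faile, and S.~G. Krupa.
Solutions to conservation laws are H\"older-stable in $L^2$ in the weak-BV setting.
arXiv:2507.23645.

\bibitem[CKV22]{CKV22} G.~Chen, S.~G. Krupa, and A.~F. Vasseur.
Uniqueness and weak-BV stability for $2\times2$ conservation laws.
\emph{Arch. Ration. Mech. Anal.}, 246:299--332, 2022.

\bibitem[Daf79]{Daf79} C.~M. Dafermos.
The second law of thermodynamics and stability.
\emph{Arch. Rational Mech. Anal.}, 70:167--179, 1979.

\bibitem[Daf10]{Daf10} C.~M. Dafermos.
\emph{Hyperbolic Conservation Laws in Continuum Physics}. Springer, third edition, 2010.

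\bibitem[DG16]{DG16} A.~Dedner and J.~Giesselmann.
A posteriori analysis of fully discrete method of lines DG schemes for systems of
conservation laws. \emph{SIAM J. Numer. Anal.}, 54:3523--3549, 2016. arXiv:1510.05430.

\bibitem[DiP79]{DiP79} R.~J. DiPerna.
Uniqueness of solutions to hyperbolic conservation laws.
\emph{Indiana Univ. Math. J.}, 28:137--188, 1979.

\bibitem[DMO07]{DMO07} A.~Dedner, C.~Makridakis, and M.~Ohlberger.
Error control for a class of Runge--Kutta discontinuous Galerkin methods for nonlinear
conservation laws. \emph{SIAM J. Numer. Anal.}, 45:514--538, 2007.

\bibitem[DOW04]{DOW04} C.~De~Lellis, F.~Otto, and M.~Westdickenberg.
Minimal entropy conditions for Burgers equation.
\emph{Quart. Appl. Math.}, 62:687--700, 2004.

\bibitem[GK23]{GK23} J.~Giesselmann and S.~G. Krupa.
Theory of shifts, shocks, and the intimate connections to $L^2$-type a posteriori error
analysis of numerical schemes for hyperbolic problems. arXiv:2306.06538.

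\bibitem[GKV23]{GKV23} W.~M. Golding, S.~G. Krupa, and A.~F. Vasseur.
Sharp $a$-contraction estimates for small extremal shocks.
\emph{J. Hyperbolic Differ. Equ.}, 20:541--602, 2023.

\bibitem[GMP15]{GMP15} J.~Giesselmann, C.~Makridakis, and T.~Pryer.
A posteriori analysis of discontinuous Galerkin schemes for systems of hyperbolic
conservation laws. \emph{SIAM J. Numer. Anal.}, 53:1280--1303, 2015.

\bibitem[GS23]{GS23} J.~Giesselmann and A.~Sikstel.
A-posteriori error estimates for systems of hyperbolic conservation laws. arXiv:2305.01340.

\bibitem[KO00]{KO00} D.~Kr\"oner and M.~Ohlberger.
A posteriori error estimates for upwind finite volume schemes for nonlinear conservation laws
in multidimensions. \emph{Math. Comp.}, 69:25--39, 2000.

\bibitem[Kon02]{Kon02} D.-X. Kong.
Formation and propagation of singularities for $2\times2$ quasilinear hyperbolic systems.
\emph{Trans. Amer. Math. Soc.}, 354:3155--3179, 2002.

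\bibitem[Kru20]{Kru20} S.~G. Krupa.
Criteria for the $a$-contraction and stability for the piecewise-smooth solutions to
hyperbolic balance laws. \emph{Commun. Math. Sci.}, 18:1493--1537, 2020.

\bibitem[Kru21]{Kru21} S.~G. Krupa.
Finite time stability for the Riemann problem with extremal shocks for a large class of
hyperbolic systems. \emph{J. Differential Equations}, 273:122--171, 2021.

\bibitem[KV16]{KV16} M.-J. Kang and A.~F. Vasseur.
Criteria on contractions for entropic discontinuities of systems of conservation laws.
\emph{Arch. Ration. Mech. Anal.}, 222:343--391, 2016.

\bibitem[Laf04]{Laf04} M.~Laforest.
A posteriori error estimate for front-tracking: systems of conservation laws.
\emph{SIAM J. Math. Anal.}, 35:1347--1370, 2004.

\bibitem[Leb94]{Leb94} M.-P. Lebaud.
Description de la formation d'un choc dans le $p$-syst\`eme.
\emph{J. Math. Pures Appl.}, 73:523--565, 1994.

\bibitem[Lew04]{Lew04} M.~Lewicka.
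Well-posedness for hyperbolic systems of conservation laws with large BV data.
\emph{Arch. Ration. Mech. Anal.}, 173:415--445, 2004.

\bibitem[LV11]{LV11} N.~Leger and A.~Vasseur.
Relative entropy and the stability of shocks and contact discontinuities for systems of
conservation laws with non-BV perturbations.
\emph{Arch. Ration. Mech. Anal.}, 201:271--302, 2011.

\bibitem[LX93]{LX93} P.~LeFloch and Z.~Xin.
Uniqueness via the adjoint problems for systems of conservation laws.
\emph{Comm. Pure Appl. Math.}, 46:1499--1533, 1993.

\bibitem[LY85]{LY85} T.-T. Li and W.-C. Yu.
\emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}.
Duke University Mathematics Series V, 1985.

\bibitem[NT92]{NT92} H.~Nessyahu and E.~Tadmor.
The convergence rate of approximate solutions for nonlinear scalar conservation laws.
\emph{SIAM J. Numer. Anal.}, 29:1505--1519, 1992.

\end{thebibliography}

\end{document}
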